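\documentclass[10pt, leqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ph}{\varphi}
\newcommand{\ten}{\otimes}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Av}{Av}

\title{Selflessness of twisted Araki-Woods $C^\ast$-algebras}
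\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the twisted Araki-Woods $C^*$-algebra of a compatible, braided, crossing symmetric twist of norm less than one is completely selfless in every dimension at least two. No further hypothesis is needed in finite dimension or in the tracial case, and a mild one is needed otherwise. This extends the theorem of Kumar, Lu and Wang on $q$-Araki-Woods algebras. In finite dimension the centralizer is completely selfless as well, by a general criterion that uses only smooth conjugate variables and no rapid decay. We also show that these results cannot be reduced to the free case by an isomorphism: for $q\ne0$ and all large finite $d$, the $q$-Gaussian factor on $d$ generators is not a free group factor.
\end{abstract}

\maketitle

\section{Introduction}

The $q$-commutation relations of Bo\.zejko and Speicher \cite{BS91} belong to a larger family, in which the number $q$ is replaced by a self-adjoint operator $T$ on $\cH\ten\cH$, called a twist \cite{BS94,JSW95}. When $T$ satisfies the braid relation and $\|T\|<1$, the relations are realized by bounded operators on a twisted Fock space. Correa da Silva and Lechner \cite{CL23} combined this construction with a standard subspace $H\subset\cH$. They showed that, for twists compatible with the modular operator $\Delta$ of $H$, the vacuum is separating exactly when $T$ is braided and crossing symmetric. We write $A_T(H)$ for the $C^*$-algebra generated by the field operators and $\ph$ for its vacuum state. The choice $T=0$ gives Shlyakhtenko's free Araki-Woods algebras \cite{Shl97}. Taking $T$ to be $q$ times the flip gives Hiai's $q$-Araki-Woods algebras \cite{Hia03}, and for $\Delta=1$ the $q$-Gaussian algebras.

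For multiples of the flip, much has been learned recently. Amrutam, Jekel and Wasilewski \cite{AJW26} proved simplicity of $q$-Gaussian $C^*$-algebras from a spectral gap and rapid decay. Klisse and Pagliero \cite{KP26} proved complete selflessness of $q$-Gaussian and of free Araki-Woods $C^*$-algebras. Kumar, Lu and Wang \cite{KLW26} then proved it for all $q$-Araki-Woods $C^*$-algebras in dimension at least two. Their argument rests on explicit Wick formulas on a two-dimensional plane and on exhaustion by finite-dimensional subspaces. Neither tool is available for a general twist, which may have no nontrivial invariant subspace \cite{Yan24}. In finite dimension, Yang \cite{Yan24} constructed conjugate variables for general twists and deduced factoriality. We know of no earlier selflessness result for general twists.

We recall the terminology. Following Robert \cite{Rob25}, a $C^*$-probability space $(\cA,\ph)$ with $\cA\neq\mathbb C$ is \emph{selfless} if the diagonal embedding of $\cA$ into some norm ultrapower extends to a state-preserving embedding of the reduced free product $(\cA,\ph)*(\cA,\ph)$. It is \emph{completely selfless}, in the sense of Ozawa \cite{Oza25}, if this embedding can be chosen compatible with all minimal tensor products. Suppose that $\ph$ is faithful and $(\cA,\ph)$ is selfless. Then $\cA$ is simple. It is purely infinite if $\ph$ is not a trace, and otherwise it has a unique trace, strict comparison and stable rank one \cite[Theorem 3.1]{Rob25}.

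We say that $T$ has \emph{compact slices} if the operator $K_{\eta,\eta'}$ on $\cH$ defined by
\[
\ip{\alpha}{K_{\eta,\eta'}\beta}=\ip{\eta\ten\alpha}{T(\eta'\ten\beta)}
\]
is compact for all $\eta,\eta'\in\cH$. Our main result is the following.

\begin{theorem}\label{main}
Let $H\subset\cH$ be a standard subspace with $\dim\cH\ge2$, and let $T$ be a compatible, braided, crossing symmetric twist with $\|T\|<1$. Assume that $T$ has compact slices or that $\log\Delta$ has nonempty essential spectrum. Then $(A_T(H),\ph)$ is completely selfless. In particular, $A_T(H)$ is simple, and it is purely infinite when $\Delta\ne1$.

If $\dim\cH<\infty$, then every $C^*$-algebra between the centralizer $A_T(H)^\ph$ and $A_T(H)$ is completely selfless.
\end{theorem}

The assumption holds automatically whenever $\Delta$ is bounded, and so in finite dimension and in the tracial case. It also holds, for arbitrary $\Delta$, for $q$-twists and mixed $q_{ij}$-twists, whose slices are limits of finite rank operators. Thus Theorem~\ref{main} contains \cite[Theorem 1.1]{KLW26}. Its last assertion adds to that paper even for $q$-twists. There the centralizer is shown to be simple with a unique trace in dimension two, whereas here it also has strict comparison and stable rank one, in every finite dimension.

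The conditions $\dim\cH\geq2$ and $\|T\|<1$ cannot be dropped: dimension one gives a commutative algebra, and minus the flip gives Clifford algebras. One case is left open, namely an infinite-dimensional $\cH$ on which $\log\Delta$ has compact resolvent and $T$ has a noncompact slice. We do not know whether such twists exist.

We now describe the proof. The finite-dimensional case follows from a general criterion. Its hypothesis (Definition~\ref{def:C1}) is the norm-topology version of the Lipschitz condition on conjugate variables.

\begin{theorem}\label{criterion}
Let $M$ be a von Neumann algebra with a faithful normal state $\ph$. Suppose that $M$ is generated by a finite, algebraically free set $G=G^*$ of eigenoperators of $\sigma^\ph$, with $|G|\ge2$ and $C^1$ conjugate variables. Put $\cA=C^*(1,G)$ and $\cA^\ph=\cA\cap M^\ph$. Then every $C^*$-algebra between $\cA^\ph$ and $\cA$ is completely selfless with respect to $\ph$.
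\end{theorem}

The criteria of \cite{AJW26,KLW26} assume rapid decay and conclude Dixmier averaging. Theorem~\ref{criterion} asks for slightly more regularity of the conjugate variables, drops rapid decay, and concludes complete selflessness. It applies, for example, to every bounded self-adjoint tuple of length at least two that satisfies the Schwinger-Dyson equation of a polynomial potential, convex or not.

The idea is to construct a derivation that vanishes on a diffuse abelian subalgebra of the centralizer. The adjoints of its slices behave like creation operators with respect to that subalgebra. A normalized sum of random conjugates of one such operator then satisfies the Toeplitz relation in Ozawa's criterion. In infinite dimension we use creation operators of long tensors instead.

A natural strengthening of the theorem of \cite{KLW26} would be that, in finite dimension, every $q$-Araki-Woods $C^*$-algebra is isomorphic to its free counterpart. This holds when $|q|$ is small in terms of the remaining data, by free monotone transport \cite{GS14,Nel15}. For infinitely many generators it fails \cite{BCKW23,Cas23}; see also \cite{DY26}. We show that it fails in finite dimension too, already for von Neumann algebras. Let $A_q(\mathbb R^d)$ denote the $q$-Gaussian $C^*$-algebra.

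\begin{theorem}\label{noniso}
For every $q\in(-1,1)\setminus\{0\}$ there is $d_0$ such that, for all integers $d\ge d_0$ and all $2\le n\le\infty$, the factor $A_q(\mathbb R^d)''$ is not isomorphic to $L(\mathbb F_n)$. In particular, $A_q(\mathbb R^d)\not\cong A_0(\mathbb R^d)$.
\end{theorem}

Section~\ref{sec:prelim} recalls twisted Fock spaces and the Toeplitz criterion. Section~\ref{sec:der} constructs the derivation, and Section~\ref{sec:crit} proves Theorem~\ref{criterion}. Section~\ref{sec:est} contains the Fock space estimates, and Section~\ref{sec:main} proves Theorem~\ref{main}. Section~\ref{sec:noniso}, which is independent of Sections~\ref{sec:der}--\ref{sec:main}, proves Theorem~\ref{noniso}.

\section{Preliminaries}\label{sec:prelim}

Inner products are linear in the second variable. Let $H\subset\cH$ be a standard subspace, with Tomita operator $S=J\Delta^{1/2}$, and put $F=S^*$. Let $T=T^*\in B(\cH\ten\cH)$ satisfy $\|T\|<1$ and the braid relation $T_1T_2T_1=T_2T_1T_2$. Put $\rho=\max(\|T\|,1/2)$. In Sections~\ref{sec:prelim}, \ref{sec:est} and \ref{sec:main}, the letter $C$ denotes constants depending only on $\rho$.

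For $\sigma\in S_n$, let $T_\sigma$ be the product of twists along a reduced word for $\sigma$. The operator $P_n=\sum_{\sigma\in S_n}T_\sigma$ is positive and invertible \cite{BS94}. Let $\cH_n$ be $\cH^{\ten n}$ with the inner product $\ip{\cdot}{P_n\,\cdot}$. Let $\cF=\bigoplus_{n\ge0}\cH_n$, where $\cH_0=\mathbb C\Omega$, and let $Q_n$ be the projection onto $\cH_n$. Write $R_{a,b}\colon\cH_a\ten\cH_b\to\cH_{a+b}$ for concatenation. Write $T_{k,l}\colon\cH_k\ten\cH_l\to\cH_l\ten\cH_k$ for the product of the $kl$ twists that interchanges the two blocks.

\begin{lemma}\label{facts}
We have $\|R_{a,b}\|,\|R_{1,b}^{-1}\|,\|R_{a,1}^{-1}\|\le C$ and $\|T_{k,l}\|\le\rho^{kl}$. Moreover,
\begin{equation}\label{shuffle}
R_{a+b,c}^*R_{a,b+c}=\sum_{k=0}^{\min(a,c)}(R_{a-k,b+k}\ten R_{k,c-k})(1\ten T_{k,b+k}\ten1)(R^*_{a-k,k}\ten R^*_{b+k,c-k}).
\end{equation}
\end{lemma}
\begin{proof}
For the bounds on $R_{a,b}$ and $R_{1,b}^{-1}$, see \cite{BS94,Nou04} and \cite[Theorem 6]{Boz98}. The bound on $R_{a,1}^{-1}$ follows by reversing the tensor factors. By the braid relation, $T_{k,l}$ intertwines $P_k\ten P_l$ with $P_l\ten P_k$, so its twisted and untwisted norms agree.

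The operator $R^*_{a+b,c}$ is the sum of the $T_\sigma$ over all ways of selecting $a+b$ letters and moving them to the left. Grouping the selections by the number $k$ of unselected letters among the first $a$ gives \eqref{shuffle}.
\end{proof}

For $\xi\in\cH_n$, put $\ell(\xi)\zeta=\xi\ten\zeta$ and $r(\xi)\zeta=\zeta\ten\xi$. These operators have norm at most $C\|\xi\|$, and we extend $\ell$ linearly to finite sums of homogeneous vectors. For an orthonormal family $(e_i)$ in $\cH$, Lemma~\ref{facts} gives
\begin{equation}\label{bessel}
\Big\|\sum_i\ell(e_i)\ell(e_i)^*\Big\|\le C,\qquad\Big\|\sum_ir(e_i)r(e_i)^*\Big\|\le C.
\end{equation}
The left and right fields are
\[
X(\eta)=\ell(\eta)+\ell(S\eta)^*\quad(\eta\in\dom S),\qquad X'(\eta)=r(\eta)+r(F\eta)^*\quad(\eta\in\dom F).
\]
We put $A_T(H)=C^*(1,X(\eta):\eta\in H)$ and $\ph=\ip{\Omega}{\cdot\,\Omega}$.

The twist is \emph{compatible} if it commutes with every $\Delta^{it}\ten\Delta^{it}$. Crossing symmetry is a KMS-type condition on the matrix coefficients of $T$. We use it only through \cite{Yan24} and the following consequences \cite[Theorem 3.22, Corollary 3.23, Proposition 3.25]{CL23}: the vector $\Omega$ is cyclic and separating for $A_T(H)''$, left and right fields commute, and $\sigma^\ph_t(X(\eta))=X(\Delta^{it}\eta)$.

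We shall verify selflessness by Ozawa's criterion \cite[Theorem 13]{Oza25}, in the form for inclusions given by \cite[Theorem C]{KP26}.

\begin{theorem}[\cite{Oza25,KP26}]\label{toeplitz}
Let $\cA_0\subseteq\cA\subseteq B(\mathcal K)$ be unital $C^*$-algebras, and let $\Omega\in\mathcal K$ be a unit vector whose state $\ph$ is faithful on $\cA$. Suppose that a bounded net $(Y_i)$ in $B(\mathcal K)$ satisfies
\[
\operatorname{dist}(Y_i+Y_i^*,\cA_0)\to0,\qquad\|Y_i^*xY_i-\ph(x)1\|\to0,\qquad\|Y_i^*x\Omega\|\to0\qquad(x\in\cA).
\]
Then every $C^*$-algebra between $\cA_0$ and $\cA$ is completely selfless with respect to $\ph$.
\end{theorem}

\section{Derivations from finite free Fisher information}\label{sec:der}

In this section and the next, $M$, $\ph$, $G$ and $\cA$ are as in Theorem~\ref{criterion}. They act on $L^2=L^2(M,\ph)$, with cyclic vector $\Omega$. If $\sigma_t^\ph(c)=\lambda^{it}c$, then $\ph(cx)=\lambda\ph(xc)$ for all $x\in M$. On tensors we use the operations
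\[
a(x\ten y)b=ax\ten yb,\qquad(x\ten y)\#(a\ten b)=xa\ten by,\qquad(x\ten y)^\dagger=y^*\ten x^*.
\]
For $c\in G$, let $\partial_c$ be the derivation on $\mathbb C\langle G\rangle$ that sends $c$ to $1\ten1$ and the other generators to $0$.

\begin{definition}\label{def:C1}
The set $G$ has \emph{$C^1$ conjugate variables} if, for every $c\in G$, there is $\xi_c\in\cA$ such that
\[
\ph(\xi_cx)=(\ph\ten\ph)(\partial_cx),\qquad x\in\mathbb C\langle G\rangle,
\]
and $\xi_c$ is the norm limit of polynomials $p_n$ for which each sequence $(\partial_bp_n)_n$, $b\in G$, converges in $\cA\ten_{\min}\cA^{\mathrm{op}}$.
\end{definition}

The vector $\xi_c^*\Omega$ is the conjugate variable of \cite{Nel17}, so $G$ has finite free Fisher information. By \cite[Theorem A]{Nel17}, it follows that $M^\ph$ is a $\mathrm{II}_1$ factor and $(M^\ph)'\cap M=\mathbb C1$.

\subsection{A liberation derivation}
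We choose $c\in G$, with eigenvalue $\lambda$, and two self-adjoint elements $g,h\in\cA^\ph$.
\begin{itemize}
\item If some eigenvalue differs from $1$, take $c$ with $\lambda<1$, and put $g=cc^*$ and $h=c^*c$.
\item Otherwise, make $G$ consist of self-adjoint elements by a linear change of variables. Let $g=c$ and $h$ be two distinct generators.
\end{itemize}
The distribution of $h$ has no atoms, by \cite[Theorem 5.9, Corollary 5.10]{Nel17} in the first case and by \cite{Voi98} in the second. After an affine change of $g$, we may assume that $\ph(g)=0$ and $\ph(g^2)=1$. Define
\[
\delta(x)=\partial_cx\#(1\ten c)-\partial_{c^*}x\#(c^*\ten1),
\]
and write $\delta(x)=\sum x_{(1)}\ten x_{(2)}$. For $c=c^*$ this is the liberation derivation of Voiculescu \cite{Voi99}. It commutes with the modular group and satisfies
\begin{gather}
\delta(h)=0,\qquad\delta(g)=1\ten g-g\ten1,\qquad\delta(x^*)=-\delta(x)^\dagger,\label{basic}\\
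(\id\ten\delta)\delta(x)-(\delta\ten\id)\delta(x)=\sum x_{(1)}\ten1\ten x_{(2)}.\label{curv}
\end{gather}
Both sides of \eqref{curv} are derivations, so it is enough to check it on $G$, where it is immediate.

\begin{lemma}
The element $j=c\xi_c-\lambda\xi_{c^*}c^*$ lies in $\cA^\ph$, and it satisfies $j^*=-j$ and
\begin{equation}\label{conj}
\ph(jx)=(\ph\ten\ph)(\delta x).
\end{equation}
The derivation $\delta$ is closable as a map from $\cA$ to $\cA\ten_{\min}\cA^{\mathrm{op}}$, and $j\in\dom\bar\delta$.
\end{lemma}
\begin{proof}
The KMS condition and the Leibniz rule give
\begin{align*}
\ph(c\xi_cx)=\lambda\ph(\xi_cxc)&=\lambda\ph(x)+(\ph\ten\ph)(\partial_cx\#(1\ten c)),\\
\lambda\ph(\xi_{c^*}c^*x)&=\lambda\ph(x)+(\ph\ten\ph)(\partial_{c^*}x\#(c^*\ten1)).
\end{align*}
Subtracting proves \eqref{conj}. Modular invariance of $\delta$ gives $j\in M^\ph$, and then \eqref{basic} gives $j^*=-j$.

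Suppose that $p_n\to0$ and $\delta(p_n)\to Z$. Applying \eqref{conj} to $ap_nb$ shows that $(\ph\ten\ph)(aZb)=0$ for all polynomials $a,b$, so $Z=0$. The last assertion follows from Definition~\ref{def:C1}.
\end{proof}

We write $\delta$ for the closure as well. It vanishes on $\cB=C^*(1,h)$. Let $\cP$ be the algebra generated by $G$ and $\cB$. It is spanned by eigenoperators, $\delta$ maps it into the algebraic tensor product $\cP\ten\cP$, and \eqref{basic}--\eqref{conj} hold on it.

\subsection{Slices and a Toeplitz-type relation}
For $w\in\cA$ and $x,y\in\dom\delta$, put $\delta_w(x)=(\ph\ten\id)(w\,\delta(x))\in\cA$. Then
\begin{equation}\label{leib}
\delta_w(xy)=\delta_w(x)y+\delta_{wx}(y).
\end{equation}
The boundedness assertion below is a variant of Dabrowski's estimate \cite{Dab10,Dab14}; compare \cite{AJW26} and \cite[Section 3]{KLW26}. We also need the exact identity \eqref{DD}.

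\begin{proposition}
For $w\in\cP$, the map $x\Omega\mapsto\delta_w(x)\Omega$ extends to a bounded operator $D_w$ on $L^2$. Put $D=D_1$. Then $D^*=D-j$, and for $w,x\in\cP$,
\begin{align}
D_wx&=D_{wx}+\delta_w(x),\label{Dx}\\
D_wD^*&=\ph(w)D+D_{\delta_1(w^*)^*}-\delta_w(j).\label{DD}
\end{align}
\end{proposition}
\begin{proof}
Let $x,y\in\cP$. Apply \eqref{conj} to $x\,\sigma^\ph_{-i}(y^*)$. By \eqref{basic} and the KMS condition, we obtain
\begin{equation}\label{adj}
\ph(y^*\delta_1(x))=\ph(y^*jx)+\ph(\delta_1(y)^*x).
\end{equation}
By continuity, this holds for all $x,y\in\dom\delta$. Apply $\ph\ten\ph(w\,\cdot)\ten\id$ to \eqref{curv}, and use \eqref{adj} with $y=w^*$. This gives
\[
\delta_w(\delta_1(x))=\ph(w)\delta_1(x)+\delta_{wj}(x)+\delta_{\delta_1(w^*)^*}(x).
\]
Put $x'=\delta_1(x)-jx$. By \eqref{leib},
\begin{equation}\label{xprime}
\delta_w(x')=\ph(w)\delta_1(x)+\delta_{\delta_1(w^*)^*}(x)-\delta_w(j)x.
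\end{equation}
Now \eqref{adj}, followed by \eqref{xprime} with $w=1$, yields
\[
\|x'\|_2^2=\ph(x^*\delta_1(x'))=\ph(x^*x')+\ph\bigl(x^*(j-\delta_1(j))x\bigr).
\]
Hence $\|x'\|_2$ is at most a constant times $\|x\|_2$, so $D$ is bounded. By \eqref{adj}, $D^*=D-j$. By \eqref{leib}, $D_w=Dw-\delta_1(w)$ is bounded and \eqref{Dx} holds. Finally, \eqref{xprime} is \eqref{DD}.
\end{proof}

\begin{lemma}\label{expand}
For $a,b\in\cP$ there is a map $\Phi_{a,b}\colon\cA\to B(L^2)$ such that
\[
D_a\,y\,D_b^*=\Phi_{a,b}(y)+\delta_a(y)D_b^*+D_{a\,\delta_b(y^*)^*},\qquad y\in\cP.
\]
The map $\Phi_{a,b}$ is a norm limit of finite sums of maps $y\mapsto\ph(\alpha y\beta)Z$, with $\alpha,\beta\in\cP$ and $Z\in B(L^2)$.
\end{lemma}
\begin{proof}
Put $w=ay$, so that $D_ay=D_w+\delta_a(y)$. Since $D_b^*=b^*D^*-\delta_1(b)^*$, identity \eqref{Dx} gives
\[
D_wD_b^*=D_{wb^*}D^*+\delta_w(b^*)D^*-D_{w\delta_1(b)^*}-\delta_w(\delta_1(b)^*).
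\]
Expand the first term by \eqref{DD}, and note that \eqref{leib} gives
\[
\delta_1(bw^*)^*=w\delta_1(b)^*+a\,\delta_b(y^*)^*+\delta_{by^*}(a^*)^*.
\]
We obtain the stated formula with
\[
\Phi_{a,b}(y)=\ph(ayb^*)D-\delta_{ayb^*}(j)+\delta_{ay}(b^*)D^*-\delta_{ay}(\delta_1(b)^*)+D_{\delta_{by^*}(a^*)^*}.
\]
Every term but the second is a finite sum of the required form. For the second, approximate $\delta(j)$ by elements of $\cP\ten\cP$.
\end{proof}

Let $\mathcal N$ be the linear span of the operators $D_a^*Z$, with $a\in\cP$ and $Z\in B(L^2)$, and of their adjoints.

\begin{lemma}\label{Lz}
Put $L=D^*g-D_g^*$ and $z=L+L^*$. Then $z\in\cA^\ph$, and both $z^2-L^*L$ and $gz-1-g^2$ lie in $\mathcal N$.
\end{lemma}
\begin{proof}
By \eqref{basic} and \eqref{Dx}, we have $Dg=D_g+g$ and $D_gg=D_{g^2}-1$. Hence $D^*g-D_g=g-jg$, and so $z=2g+gj-jg\in\cA^\ph$. Next, $z^2-L^*L=Lz+(L^2)^*\in\mathcal N$. Finally, $gL^*\in\mathcal N$ and $gL=1+g^2+D_g^*g-D_{g^2}^*$.
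\end{proof}

\section{Selflessness of \texorpdfstring{$C^*$}{C*}-algebras generated by eigenoperators}\label{sec:crit}

For a unitary $w\in M^\ph$, let $\Ad w$ be the unitary $x\Omega\mapsto wxw^*\Omega$ on $L^2$. For a random vector $\zeta$, put
\[
\theta(\zeta)=\sup_{\|\eta\|\le1}\E|\ip\eta\zeta|^2.
\]
If $\zeta$ is uniformly distributed on $\zeta_1,\dots,\zeta_n$, then $\theta(\zeta)^2\le n^{-2}\sum_{k,l}|\ip{\zeta_k}{\zeta_l}|^2$.

\begin{lemma}\label{flat}
\begin{enumerate}
\item[(i)] Let $U$ be uniformly distributed on $e^{ih},e^{2ih},\dots,e^{Nih}$. Then $\theta(U\zeta)\to0$ as $N\to\infty$, for every $\zeta\in L^2$.
\item[(ii)] There are unitaries $w_1,w_2,\ldots\in\cA^\ph$ with the following property. If $v$ is uniformly distributed on $w_1,\dots,w_m$, then $\theta(\Ad(v^{\pm1})\zeta)\to0$ as $m\to\infty$, for every $\zeta\perp\Omega$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) is Wiener's lemma, since $e^{ih}$ has no eigenvectors.

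For (ii), note that every unitary of the $\mathrm{II}_1$ factor $M^\ph$ is a product of unitaries that equal $1$ off projections of arbitrarily small trace. Finite-dimensional unitary groups have no small subgroups. So $\mathcal U(M^\ph)$ acts trivially on any finite-dimensional $\Ad$-invariant subspace. Since $(M^\ph)'\cap M=\mathbb C1$, the representation $\Ad$ on $L^2\ominus\mathbb C\Omega$ is therefore weakly mixing. That is, any finitely many of its matrix coefficients can be made small simultaneously.

The algebra $\cA^\ph$ is weakly dense in $M^\ph$, so by Kaplansky's theorem this can be done with unitaries of $\cA^\ph$. Choose the $w_l$ recursively so that
\[
\max_{k<l}|\ip{\Ad(w_k^{\pm1})\zeta}{\Ad(w_l^{\pm1})\zeta}|\to0\qquad(l\to\infty)
\]
for both signs and for all $\zeta$ in a countable dense subset of $\Omega^\perp$.
\end{proof}

\begin{lemma}\label{asym}
Fix $a,b\in\cP$ and $x_0,\dots,x_r\in\cA$. Let $y=x_0u_1x_1\cdots u_rx_r$, where $u_1,\dots,u_r$ are random unitaries in $\cB$, possibly depending on $N$. Let $U$ and $U'$ be distributed as in Lemma~\ref{flat}(i), each independent of $(u_1,\dots,u_r)$. Then, in probability as $N\to\infty$,
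\[
\|D_aU^*yU'D_b^*-\Phi_{a,b}(U^*yU')\|\to0.
\]
If $U$ is independent of $(U',u_1,\dots,u_r)$, then also $\|\Phi_{a,b}(U^*yU')\|\to0$ in probability.
\end{lemma}
\begin{proof}
We may assume that the $x_k$ lie in $\cP$. Since $\delta$ vanishes on $\cB$, the tensor $\delta(y)$ is a sum of a bounded number of terms $y_{(1)}\ten y_{(2)}$ whose legs are words of the same kind as $y$. The same holds for $\delta(y^*)$. For such words $w$, both $\|w\|$ and $\|D_w\|\le\|D\|\|w\|+\|\delta_1(w)\|$ are bounded independently of the unitaries.

The first error term in Lemma~\ref{expand} involves
\[
\delta_a(U^*yU')=\sum\ip{Ua^*\Omega}{y_{(1)}\Omega}\,y_{(2)}U'.
\]
The second is a linear combination of operators $D_w$ as above, with coefficients $\overline{\ip{U'b^*\Omega}{(y^*)_{(1)}\Omega}}$. All these coefficients tend to $0$ in mean square, by independence and Lemma~\ref{flat}(i). The last assertion follows in the same way from $\ph(\alpha U^*yU'\beta)=\ip{U\alpha^*\Omega}{yU'\beta\Omega}$.
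\end{proof}

\begin{proof}[Proof of Theorem~\ref{criterion}]
Let $U_1,\dots,U_m$ and $v_1,\dots,v_m$ be independent copies of the variables $U$ and $v$ in Lemma~\ref{flat}. Put $V_i=v_iU_i\in\cA^\ph$. With $L$ and $z$ as in Lemma~\ref{Lz}, set
\[
\Av(Z)=\frac1m\sum_{i=1}^mV_iZV_i^*,\qquad Y=\sqrt m\,\Av(L),\qquad B=\Av(z^2),\qquad\kappa=\ph(z^2).
\]
Then $Y+Y^*$ and $B$ lie in $\cA^\ph$. All limits below are in probability, with first $N\to\infty$ and then $m\to\infty$. We write $Z\approx Z'$ if $\|Z-Z'\|\to0$ in this sense.

For fixed $m$, the $v_i$ take finitely many values, so Lemma~\ref{asym} may be applied conditionally on them. Since $L^*=gD-D_g$, that lemma also holds with $L^*$ and $L$ in place of $D_a$ and $D_b^*$. The corresponding map $\Phi$ has the form described in Lemma~\ref{expand}, and $\Phi(1)=L^*L$.

\medskip
\textit{Step 1: operator-norm bounds.} For fixed $m$ and $i\ne k$, Lemma~\ref{asym} gives $D_aV_i^*V_kD_b^*\to0$ as $N\to\infty$. Hence, with probability tending to one,
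\[
\|Y\|\le\|L\|+1,\qquad\|\Av(D_a^*D_a)\|=\frac1m\bigl\|(D_aV_i^*V_kD_a^*)_{i,k}\bigr\|\le\frac{\|D_a\|^2+1}{m}.
\]
By the Cauchy-Schwarz inequality, $\Av(Z)\approx0$ for every $Z\in\mathcal N$. Lemma~\ref{Lz} and $(z-g)^2\ge0$ now give
\[
B\approx\Av(L^*L),\qquad B\ge\Av(gz+zg-g^2)\approx2+\Av(g^2).
\]
So $B\ge1$ with probability tending to one. In particular, $\kappa=\ph(B)\ge1$.

\medskip
\textit{Step 2: $\|B-\kappa\|_2\to0$.} Put $\zeta=(z^2-\kappa)\Omega$. By independence,
\[
\E\|B-\kappa\|_2^2\le\frac{\|\zeta\|^2}{m}+\bigl\|\E\Ad(v)\,\E\Ad(U)\zeta\bigr\|^2.
\]
By the mean ergodic theorem, $\E\Ad(U)\zeta$ converges as $N\to\infty$ to a vector $\zeta_\infty\perp\Omega$. Finally, $\|\E\Ad(v)\zeta_\infty\|^2\le\theta(\Ad(v)\zeta_\infty)\to0$.

\medskip
\textit{Step 3: for $x\in\cP$ and $y=B^rxB^s$,}
\begin{equation}\label{step3}
Y^*yY\approx\frac1m\sum_{i=1}^mV_i\,\Phi(V_i^*yV_i)\,V_i^*.
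\end{equation}
The difficulty is that $y$ depends on the same unitaries as $Y$. Expand each factor $B$. Then $y$ is the average, over $\mathbf k\in\{1,\dots,m\}^{r+s}$, of words $y_{\mathbf k}$ that involve only the $V_i$ with $i$ occurring in $\mathbf k$.

Fix $\mathbf k$, and delete from $Y$ the at most $r+s$ summands with these indices. This changes $Y$ by $O(m^{-1/2})$ in norm. For any two remaining indices $i,i'$, Lemma~\ref{asym} applies to $L^*V_i^*y_{\mathbf k}V_{i'}L$. As $N\to\infty$, this operator tends to $0$ if $i\ne i'$, and it approaches $\Phi(V_i^*y_{\mathbf k}V_i)$ if $i=i'$. Restoring the deleted diagonal terms costs $O(1/m)$.

So, with probability tending to one as $N\to\infty$, the two sides of \eqref{step3}, with $y_{\mathbf k}$ in place of $y$, differ by $O(m^{-1/2})$ for all $\mathbf k$ simultaneously. The implied constant does not depend on $m$. Averaging over $\mathbf k$ proves \eqref{step3}.

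\medskip
\textit{Step 4: the Toeplitz relation.} For $\alpha,\beta\in\cP$, the KMS condition gives a vector $\gamma\in L^2$ such that
\[
\ph(\alpha V_i^*y_0V_i\beta)=\ip{\Ad(U_i)\gamma}{\Ad(v_i^*)y_0\Omega},\qquad y_0\in M.
\]
This tends to $0$ in mean square for $y_0=y-\kappa^{r+s}x$, because $\|y_0\|_2\to0$ by Step~2. It also does so for $y_0=x-\ph(x)1$, by Lemma~\ref{flat}(ii). Hence
\[
\E\bigl\|\Phi(V_i^*yV_i)-\kappa^{r+s}\ph(x)L^*L\bigr\|\to0,
\]
and Steps~1 and~3 give $Y^*B^rxB^sY\approx\kappa^{r+s}\ph(x)B$. By polynomial approximation,
\[
Y^*f(B)xf(B)Y\approx f(\kappa)^2\ph(x)B
\]
for every continuous real function $f$ and every $x\in\cA$. Take $f(t)=\max(t,1)^{-1/2}$ and put $\widetilde Y=\kappa^{1/2}f(B)Yf(B)$. Then
\[
\widetilde Y+\widetilde Y^*\in\cA^\ph,\qquad\widetilde Y^*x\widetilde Y\approx\ph(x)1\quad(x\in\cA).
\]

It remains to see that $\widetilde Y^*x\Omega\to0$. For $x\in\cP$ we have $D_aU^*x\Omega=\sum\ip{Ua^*\Omega}{x_{(1)}\Omega}x_{(2)}\Omega$, which tends to $0$ as $N\to\infty$. So $L^*U^*\zeta\to0$ for every $\zeta\in L^2$, and therefore $Y^*x\Omega\to0$. By Step~2, $(f(B)-f(\kappa))x\Omega\to0$, and hence $\widetilde Y^*x\Omega\to0$.

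For any finite subset of $\cA$ and any tolerance, these estimates hold simultaneously with positive probability for suitable $m$ and $N$. Theorem~\ref{toeplitz} now applies with $\cA_0=\cA^\ph$.
\end{proof}

\section{Operator-norm estimates on twisted Fock spaces}\label{sec:est}

We return to the setting of Section~\ref{sec:prelim}.

\subsection{A tensor product estimate}
For $q$-twists, the next statement is proved in \cite[Proposition 5.1]{KLW26} by M\"obius inversion. We give a different argument.

\begin{proposition}\label{lower}
We have $\|R_{a,b}^{-1}\|\le C$ for all $a,b$. In particular, $\ell(\xi)^*\ell(\xi)\ge C^{-1}\|\xi\|^2$ for $\xi\in\cH_n$.
\end{proposition}
\begin{proof}
Put $G_{a,b}=R_{a,b}^*R_{a,b}$, with $a,b\geq1$. Iterating the one-letter bounds in Lemma~\ref{facts} gives $\|G_{a,b}^{-1}\|\le C^b$. Let $Z=1\ten R_{b,1}^*$. We have $R_{a,b}^{-1}R_{a-1,b+1}=(R_{a-1,1}\ten1)(1\ten R_{1,b}^{-1})$, which has norm at most $C$. So \eqref{shuffle} with $c=1$ reads
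\[
R_{a+b,1}^*R_{a,b+1}=(R_{a,b}\ten1)(Z+Z'),\qquad\|Z'\|\le C\rho^b.
\]
Multiply on the left by $R_{a,b}^*\ten1$, and use associativity of concatenation. This gives
\[
ZG_{a,b+1}Z^{-1}=(G_{a,b}\ten1)(1+Z'Z^{-1}).
\]
The norm of the positive operator $G_{a,b+1}^{-1}$ equals its spectral radius, which is invariant under similarity. Hence $\|G_{a,b+1}^{-1}\|\le(1-C\rho^b)^{-1}\|G_{a,b}^{-1}\|$ as soon as $C\rho^b<1$. The product of these factors converges.
\end{proof}

\subsection{Creation operators of long tensors}
Let $\mathcal C$ be the closed span of the operators $\ell(\alpha)\ell(\beta)^*$, where $\alpha$ and $\beta$ are elementary tensors or $\Omega$.

\begin{lemma}\label{long}
Let $\xi\in\cH_n$ be a unit vector.
\begin{enumerate}
\item[(i)] If $x$ is a product of $k<n$ operators $\ell(\eta)$ and $\ell(\eta)^*$ with $\|\eta\|\le1$, then $\|x\ell(\xi)-\ell(x\xi)\|\le C^k\rho^{n-k}$.
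\item[(ii)] For every $p$, we have $\|\ell(\xi)^*\ell(\xi)-1\|\le C\max_{k\le p}\|(\ell(\xi)^*\ell(\xi)-1)Q_k\|+C\rho^p$.
\item[(iii)] Suppose that $\xi$ runs through a net with $n\to\infty$ and $\ell(\eta)^*\xi\to0$ for every $\eta\in\cH$. Then $\|\ell(\xi)^*(x-\ph(x)1)\ell(\xi)\|\to0$ for every $x\in\mathcal C$.
\end{enumerate}
\end{lemma}
\begin{proof}
Keeping only the term $k=0$ in the adjoint of \eqref{shuffle} gives
\begin{equation}\label{approx}
\bigl\|R_{a,b+c}^*R_{a+b,c}-(1\ten R_{b,c})(R_{a,b}^*\ten1)\bigr\|\le C\rho^b.
\end{equation}
With $a=1$ and $b=n-1$, this proves (i) for $x=\ell(\eta)^*$. The case $x=\ell(\eta)$ is trivial, and induction on $k$ gives (i).

With $a=n$ and $b=p$, estimate \eqref{approx} shows that $\ell(\xi)^*\ell(\xi)R_{p,c}$ is within $C\rho^p$ of $R_{p,c}(\ell(\xi)^*\ell(\xi)|_{\cH_p}\ten1)$. Since $\ell(\xi)^*\ell(\xi)$ preserves degrees, Proposition~\ref{lower} gives (ii).

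In (iii), part (i) gives $\|\ell(\eta)^*\ell(\xi)\|\to0$. This settles $x=\ell(\alpha)\ell(\beta)^*$ unless $\alpha=\beta=\Omega$, in which case $x=1$.
\end{proof}

\subsection{Wick operators}
For $w\in B(\cH_l,\cH_k)$, define
\[
\Gamma(w)=\bigoplus_{m\ge0}R_{k,m}(w\ten1)R_{l,m}^*,
\]
extended by zero on degrees less than $l$. Then $\|\Gamma(w)\|\le C\|w\|$, and $\Gamma(w)\in\mathcal C$ if $w$ is compact. Clearly $\ell(\eta)\Gamma(w)=\Gamma(\ell(\eta)w)$. The adjoint of \eqref{shuffle} with $a=1$ gives
\begin{equation}\label{normal}
\ell(\eta)^*\Gamma(w)=\Gamma(\ell(\eta)^*w)+\Gamma(w')\quad\text{for some }w'\in B(\cH_{l+1},\cH_k).
\end{equation}
In particular,
\begin{equation}\label{ccr}
\ell(\eta)^*\ell(\eta')=\ip\eta{\eta'}1+\Gamma(K_{\eta,\eta'}).
\end{equation}

The next lemma is a form of the Wick formula; compare \cite{Nou04,Yan24}. When $\Delta$ is bounded, we extend $F$ to each $\cH_k$ by $F(\eta_1\ten\cdots\ten\eta_k)=F\eta_k\ten\cdots\ten F\eta_1$. This map is bounded and invertible.

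\begin{lemma}\label{wick}
Suppose that $\Delta$ is bounded. For $\xi\in\cH_n$, define Hilbert-Schmidt operators $w_k(\xi)\colon\cH_k\to\cH_{n-k}$ by
\[
\ip\zeta{w_k(\xi)\eta}=\ip{\zeta\ten F\eta}\xi.
\]
Then $W(\xi)=\sum_{k=0}^n\Gamma(w_k(\xi))$ belongs to $A_T(H)$, and $W(\xi)\Omega=\xi$. Moreover, $A_T(H)\subseteq\mathcal C$.
\end{lemma}
\begin{proof}
We use induction on $n$. By continuity, we may take $\xi$ elementary. Start with the corresponding product of $n$ fields, and subtract Wick operators of lower degree to obtain $x\in A_T(H)$ with $x\Omega=\xi$. By \eqref{normal}, $x=\sum_{k+l\le n}\Gamma(w_{k,l})$ with $w_{k,l}\in B(\cH_l,\cH_k)$.

Let $\eta=\eta_1\ten\cdots\ten\eta_l$, $x'=X'(\eta_l)\cdots X'(\eta_1)$ and $\zeta\in\cH_k$. Up to terms of lower degree, $x'\Omega=\eta$ and $x'^*\zeta=\zeta\ten F\eta$. Also $\ip\zeta{xx'\Omega}=\ip{x'^*\zeta}\xi$. Induction on $l$ shows that $Q_kxQ_l=0$ for $k+l<n$, and that $Q_kxQ_l=w_l(\xi)$ for $k+l=n$. Hence $w_{k,l}=0$ for $k+l<n$, and $x=W(\xi)$.

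Since $\Omega$ is separating, every polynomial in the fields is a sum of Wick operators, and these lie in $\mathcal C$.
\end{proof}

\section{Selflessness of twisted Araki-Woods \texorpdfstring{$C^*$}{C*}-algebras}\label{sec:main}

Put $\cA=A_T(H)$.

\subsection{Finite-dimensional setup}

\begin{proposition}\label{fin}
If $2\le\dim\cH<\infty$, then every $C^*$-algebra between $\cA^\ph$ and $\cA$ is completely selfless.
\end{proposition}
\begin{proof}
Choose a basis $(e_i)$ of eigenvectors of $\Delta$ that is permuted by $S$. Then $G=\{X(e_i)\}$ is a self-adjoint set of eigenoperators. It is algebraically free, because the top-degree part of $X(e_{i_1})\cdots X(e_{i_n})\Omega$ is $e_{i_1}\ten\cdots\ten e_{i_n}$.

Yang's main theorem \cite{Yan24}, which generalizes \cite{MS23}, provides vectors $\Xi_c\in\cF$ with $\ip{\Xi_c}{x\Omega}=(\ph\ten\ph)(\partial_cx)$. His formula and the estimate accompanying it show that $\|Q_n\Xi_c\|$ decays faster than every geometric sequence.

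We have $W(e_i\ten\zeta)=X(e_i)W(\zeta)-W(\ell(Se_i)^*\zeta)$. This recursion and Lemma~\ref{facts} give a constant $K$ such that, for $\zeta\in\cH_n$, the absolute values of the coefficients of the polynomial $W(\zeta)$ sum to at most $K^n\|\zeta\|$. So $\xi_c=\sum_nW(Q_n\Xi_c)^*$ is a power series in $G$ with infinite radius of convergence. Thus $G$ has $C^1$ conjugate variables, and Theorem~\ref{criterion} applies.
\end{proof}

\subsection{Bounded modular operator}

\begin{proposition}\label{bdd}
If $\dim\cH=\infty$ and $\Delta$ is bounded, then $(\cA,\ph)$ is completely selfless.
\end{proposition}
\begin{proof}
Fix $n\ge2$ and an orthonormal sequence $(e_i)$ in $\cH$. In this proof, $o(1)$ refers to $N\to\infty$ with $n$ fixed. Put
\[
\xi'=P_n^{-1}\Bigl(N^{-1/2}\sum_{i=1}^Ne_i^{\ten n}\Bigr)\in\cH_n.
\]
Then $\|\xi'\|^2\ge\|P_n\|^{-1}$. The twisted inner product of $\zeta\ten F\eta$ with $\xi'$ equals its untwisted inner product with $N^{-1/2}\sum e_i^{\ten n}$. Hence $\|w_k(\xi')\|=o(1)$ for $0<k<n$.

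The real or the imaginary part of $W(\xi')$ has $L^2$-norm at least $\|\xi'\|/2$. Normalize it to obtain a self-adjoint $s$ such that $\xi=s\Omega$ is a unit vector in $\cH_n$. Then $s=W(\xi)$ and $w_k(\xi)=Q_{n-k}sQ_k$. Therefore $\|w_k(\xi)\|=o(1)$ for $0<k<n$, and
\[
s=\ell(\xi)+\ell(\xi)^*+o(1),\qquad\sup_{\|\eta\|\le1}\|\ell(\eta)^*\xi\|=o(1).
\]
The second estimate holds because $\ip{\zeta}{\ell(\eta)^*\xi}=\ip\eta{w_{n-1}(\xi)F^{-1}\zeta}$.

Next, $s^2\Omega=\Omega+\xi\ten\xi+o(1)$, and this vector has degree at most $2n$. By Lemma~\ref{wick}, $s^2=1+W(\xi\ten\xi)+o(1)$. For $k<n$ we have $\ell(\xi)^*Q_k=0$ and $Q_kW(\xi\ten\xi)Q_k=0$. Consequently
\[
\ell(\xi)^*\ell(\xi)Q_k=Q_ks^2Q_k+o(1)=Q_k+o(1).
\]
Lemma~\ref{long}(ii) gives $\|\ell(\xi)^*\ell(\xi)-1\|\le C\rho^{n-1}+o(1)$.

Now let $n\to\infty$, with $N=N(n)$ large. By Lemmas~\ref{long}(iii) and~\ref{wick}, $\ell(\xi)^*x\ell(\xi)\to\ph(x)1$ for $x\in\cA$. Also $\ell(\xi)^*\to0$ strongly. So Theorem~\ref{toeplitz} applies to the operators $\ell(\xi)$.
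\end{proof}

\subsection{Unbounded modular operator}
Here creation operators themselves come close to $\cA$. A similar phenomenon is used in \cite[Section 7]{KLW26}.

\begin{proposition}\label{unbdd}
Suppose that $\Delta$ is unbounded, and that $T$ has compact slices or $\log\Delta$ has nonempty essential spectrum. Then $(\cA,\ph)$ is completely selfless.
\end{proposition}
\begin{proof}
It suffices to find a net of homogeneous unit vectors $\xi$, with degrees tending to infinity, such that
\begin{equation}\label{goal}
\operatorname{dist}(\ell(\xi),\cA)\to0,\qquad\|\ell(\xi)^*(x-\ph(x)1)\ell(\xi)\|\to0\quad(x\in\cA).
\end{equation}
Indeed, choose $y\in\cA$ with $\|y-\ell(\xi)\|\to0$. By Proposition~\ref{lower}, eventually $y^*y$ is bounded below uniformly. The isometries $y(y^*y)^{-1/2}\in\cA$ then satisfy the hypotheses of Theorem~\ref{toeplitz}.

Since $J\Delta J=\Delta^{-1}$, the spectral subspace $E_\eps$ of $\Delta$ for $(0,\eps^2]$ is infinite-dimensional for every $\eps>0$. For $e\in E_\eps$ we have $\|X(e)-\ell(e)\|\le C\eps\|e\|$. Hence, for fixed $n$,
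\begin{equation}\label{near}
\operatorname{dist}(\ell(\xi),\cA)\to0\text{ as }\eps\to0,\text{ uniformly over elementary unit vectors }\xi\in E_\eps^{\ten n}.
\end{equation}

\textit{Case 1: $T$ has compact slices.} By \eqref{ccr} and induction on the length of words, $\mathcal C$ is an algebra, so $\cA\subseteq\mathcal C$. We claim that, for all $n$ and $\eps$, there is a net of elementary unit vectors $\xi\in E_\eps^{\ten n}$ with $\ell(\eta)^*\xi\to0$ for every $\eta$. For $n=1$, take an orthonormal sequence. For the inductive step, use
\[
\ell(\eta)^*(e\ten\xi')=\ip\eta e\xi'+\Gamma(K_{\eta,e})\xi'.
\]
First choose $e$ nearly orthogonal to the given vectors $\eta$. Then $\Gamma(K_{\eta,e})\xi'\to0$ along the net for $n-1$, because $K_{\eta,e}$ is compact. The claim, \eqref{near} and Lemma~\ref{long}(iii) give \eqref{goal}.

\textit{Case 2: $\log\Delta$ has essential spectrum.} There is an orthonormal sequence $(e_i)$ in a bounded spectral subspace of $\log\Delta$. Fix $n$, and let $a_1,\dots,a_n$ be independent and uniformly distributed on $e_1,\dots,e_N$. Put
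\[
\alpha=a_1\ten\cdots\ten a_n,\qquad u=X(a_1)\cdots X(a_n),\qquad u'=X'(a_n)\cdots X'(a_1).
\]
The norm $\|\alpha\|$ is bounded above and below in terms of $n$ only. The operators $S$ and $F$ are bounded on the span of the $e_i$. So \eqref{bessel} shows that $\E\|\ell(Sa_k)^*\zeta\|^2$ and $\E\|r(Fa_k)^*\zeta\|^2$ are $O(\|\zeta\|^2/N)$ whenever $\zeta$ is independent of $a_k$. Applying the fields one at a time, we obtain, in probability as $N\to\infty$,
\[
u\zeta-\alpha\ten\zeta\to0,\qquad u'\zeta-\zeta\ten\alpha\to0,
\]
for every fixed $\zeta$ of finite degree.

A polynomial $x$ in the left fields commutes with $u'$. Taking $\zeta=\Omega$ and $\zeta=x\Omega$ gives $x\alpha-x\Omega\ten\alpha\to0$. For $x=X(S\eta)$ this says that $\ell(\eta)^*\alpha\to0$. By Lemma~\ref{long}(i),
\[
\|x\ell(\alpha)-\ell(x\Omega)\ell(\alpha)\|\le\bigl(C_x\rho^n+o(1)\bigr)\|\alpha\|,
\]
where $C_x$ depends only on $x$ and $\rho$. Lemma~\ref{long}(iii) applies to $\ell(x\Omega)\in\mathcal C$. So the second condition in \eqref{goal} holds for $\alpha/\|\alpha\|$ as $N\to\infty$ and then $n\to\infty$. By Proposition~\ref{lower}, it persists for the normalization $\xi$ of $\alpha\ten\beta$, for any homogeneous unit vector $\beta$.

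For the first condition, choose $m$ large in terms of $n$. By \eqref{near}, choose a unit vector $\beta\in\cH_m$ with $\ell(\beta)$ very close to $\cA$. Only then let $N\to\infty$. Lemma~\ref{long}(i) gives
\[
u\,\ell(\beta)=\ell(u\beta)+O_n(\rho^m)=\ell(\alpha\ten\beta)+O_n(\rho^m)+o(1).
\]
Since $u\in\cA$ has norm bounded independently of $N$, the operator $\ell(\xi)$ is as close to $\cA$ as we wish. This proves \eqref{goal}.
\end{proof}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem~\ref{main}]
Propositions~\ref{fin}, \ref{bdd} and~\ref{unbdd} cover all cases. The state $\ph$ is faithful, and it is a trace exactly when $\Delta=1$. Simplicity and pure infiniteness therefore follow from \cite[Theorem 3.1]{Rob25}.
\end{proof}

\section{\texorpdfstring{$q$}{q}-Gaussian factors and free group factors}\label{sec:noniso}

Fix $q\in(-1,1)\setminus\{0\}$. From now on $C$ denotes constants depending only on $q$, and $\eps=d^{-1/2}$. Let $e_1,\dots,e_d$ be the standard basis of $\mathbb R^d$, and put
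\[
\ell_i=\ell(e_i),\qquad r_i=r(e_i),\qquad X_i=\ell_i+\ell_i^*,\qquad X_i'=r_i+r_i^*.
\]
Let $M=A_q(\mathbb R^d)''$, with trace $\tau$. The operator $X_i'$ is right multiplication by $X_i$ on $L^2(M)$. Let $\mathsf N$ be the number operator.

\subsection{Estimates in large dimension}
The operator in (ii) below goes back to \cite{BCKW23}, where it is used to study infinitely many generators. The additional input here is (iii).

\begin{lemma}\label{larged}
\begin{enumerate}
\item[(i)] $\|\frac1d\sum_iX_i^2-1\|\le C\eps$ and $\|\frac1d\sum_iX_i\ten X_i^{\mathrm{op}}\|_{\min}\le C\eps$.
\item[(ii)] $\|\frac1d\sum_iX_iX_i'-q^{\mathsf N}\|\le C\eps$.
\item[(iii)] The matrix $(X_iX_k-qX_kX_i)_{k,i}\in M_d(M)$, with row index $k$, has norm at most $C\sqrt d$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{bessel}, the rows $(\ell_i)_i$ and $(r_i)_i$ have norm at most $C$. Hence $\|\sum_i\ell_iZ_i\|\le C\sqrt d\max_i\|Z_i\|$, and likewise for $r_i$ and for adjoints. Together with $\ell_i^*\ell_k=\delta_{ik}+q\ell_k\ell_i^*$ and $\ell_i^*r_i=r_i\ell_i^*+q^{\mathsf N}$, this proves (i) and (ii).

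For (iii), the terms $\ell_k\ell_i^*$ cancel, and
\[
X_iX_k-qX_kX_i=\bigl(\ell_i\ell_k-q\ell_k\ell_i+(1-q^2)\ell_i\ell_k^*\bigr)+\bigl(\ell_i^*\ell_k^*-q\ell_k^*\ell_i^*\bigr)+(1-q)\delta_{ik}.
\]
The first bracket defines a matrix whose rows have norm at most $C$. The second defines a matrix whose columns have norm at most $C$. Each matrix therefore has norm at most $C\sqrt d$.
\end{proof}

\subsection{Deformation and rigidity}
Suppose now that $M\cong L(\mathbb F_n)$. We use Popa's malleable deformation of free group factors \cite{Pop06,Pop07}. Realize $M$ as a free Gaussian factor and put $\widetilde M=M*M$, with $M$ as the first copy. Second quantization of rotations and of a reflection gives trace-preserving automorphisms $(\alpha_t)_{t\in\mathbb R}$ and $\beta$ of $\widetilde M$ with the following properties.
\begin{itemize}
\item The group $(\alpha_t)$ is pointwise $L^2$-continuous, and $\alpha_1(M)$ is the second copy of $M$.
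\item We have $\beta|_M=\id$ and $\alpha_t\beta\alpha_t=\beta$.
\item The $M$-$M$ bimodule $L^2(\widetilde M)\ominus L^2(M)$ and the $M$-$\alpha_1(M)$ bimodule $L^2(\widetilde M)$ are multiples of the coarse bimodule.
\end{itemize}

Let $E\colon\widetilde M\to M$ be the trace-preserving conditional expectation. For a $d$-tuple $V$ in $\widetilde M$ and $p=1,2$, put $|V|_p=(\frac1d\sum_k\|V_k\|_p^2)^{1/2}$. Maps and products act on tuples entrywise. Define
\[
\gamma_p(t)=\inf\bigl\{|X-u\alpha_t(X)u^*|_p:u\in\mathcal U(\widetilde M)\bigr\}.
\]

For a tuple $Y=u\alpha_t(X)u^*$, put $\Psi_{X,Y}(x)=\frac1d\sum_iX_ixY_i$ and $a=\Psi_{X,Y}(1)$. We use the same notation for other pairs of tuples. Apply Lemma~\ref{larged}(iii) for $X$ to the column $(Y_i)_i$ in $L^2(\widetilde M)^d$. Then exchange $X$ and $Y$, and take adjoints. This gives
\begin{equation}\label{qcomm}
|\Psi_{X,Y}(X)-qXa|_2\le C\eps,\qquad|\Psi_{X,Y}(Y)-qaY|_2\le C\eps.
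\end{equation}
By Lemma~\ref{larged}(i), (ii) and coarseness,
\begin{equation}\label{psi}
\|\Psi_{X,X}-q^{\mathsf N}E\|_{B(L^2(\widetilde M))}\le C\eps.
\end{equation}
Bo\.zejko's inequality \cite{Boz99} states that $\|W(\xi)\|\le C(k+1)\|\xi\|$ for $\xi\in\cH_k$, with $C$ independent of $d$. By duality, $\|q^{\mathsf N}E(x)\|_2\le C\|x\|_1$. Hence $\|\Psi_{X,X}(x)\|_2\le C\|x\|_1+C\eps\|x\|_2$, and the same holds for $\Psi_{Y,Y}$.

Write $x=w|x|^{1/2}\cdot|x|^{1/2}$, and view $\Psi_{X,Y}(x)$ as a row times a column. H\"older's inequality gives
\begin{equation}\label{smooth}
\|\Psi_{X,Y}(x)\|_2\le\|\Psi_{X,X}(|x^*|)\|_2^{1/2}\,\|\Psi_{Y,Y}(|x|)\|_2^{1/2}\le C\|x\|_1+C\eps\|x\|_2.
\end{equation}

\begin{lemma}\label{double}
We have $\gamma_1(2t)\le C(\gamma_2(t)^2+\eps)$.
\end{lemma}
\begin{proof}
Choose $Y=u\alpha_t(X)u^*$ such that $V=Y-X$ satisfies $|V|_2^2\le\gamma_2(t)^2+\eps^2$. For a self-adjoint contraction $b\in\widetilde M$, consider the function $s\mapsto|X-e^{isb}Ye^{-isb}|_2^2$. Its derivative at $0$ is $2i\tau(b(a-a^*))$, and its second derivative is bounded by $C$. Near-minimality, tested at $s=\pm\eps$, gives $\|a-a^*\|_1\le C\eps$. By Lemma~\ref{larged}(i), $2-a-a^*$ is within $C\eps$ of $\frac1d\sum_iV_i^2$. Therefore
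\[
\|1-a\|_1\le C(|V|_2^2+\eps).
\]

Expanding $V_i=Y_i-X_i$ gives
\[
\Psi_{X,X}(Y_k)=\frac1d\sum_iV_iY_kV_i+\Psi_{X,Y}(Y_k)+\Psi_{X,Y}(Y_k)^*-\Psi_{Y,Y}(Y_k).
\]
The first term has $L^1$-norm at most $C|V|_2^2$. By \eqref{qcomm}, applied also to the pair $(Y,Y)$, the other three terms together are within $C\eps$ of $q(aY+Ya^*-Y)$ in the norm $|\cdot|_2$. Hence
\[
|\Psi_{X,X}(Y)-qY|_1\le C(|V|_2^2+\eps).
\]
Apply $1-E$. By \eqref{psi}, $|(1-E)\Psi_{X,X}(Y)|_2\le C\eps$. Since $q\neq0$, we conclude that
\[
|Y-\beta(Y)|_1\le2|Y-E(Y)|_1\le C(|V|_2^2+\eps).
\]
Now apply $\alpha_t$, as in Popa's doubling argument. The tuple $\alpha_t(Y)$ is unitarily conjugate to $\alpha_{2t}(X)$, and $\alpha_t\beta(Y)$ is unitarily conjugate to $X$. This proves the lemma.
\end{proof}

\begin{lemma}\label{upgrade}
If $d$ is large enough in terms of $q$, then $\gamma_2(t)\le C(\gamma_1(t)+\eps)$.
\end{lemma}
\begin{proof}
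Let $Y=u\alpha_t(X)u^*$, and put $\eta=|X-Y|_1+\eps$. By \eqref{qcomm} and \eqref{smooth},
\[
|q|\,|Xa-aY|_2\le|\Psi_{X,Y}(X-Y)|_2+C\eps\le C\eta.
\]
Since $[X_k,aa^*]=(X_ka-aY_k)a^*-a(X_ka-aY_k)^*$, it follows that $|[X,aa^*]|_2\le C\eta$.

Put $b=aa^*-\tau(aa^*)1$. Lemma~\ref{larged}(i) and \eqref{psi} give
\[
|[X,b]|_2^2=2\tau\Bigl(b^2\,\frac1d\sum_kX_k^2\Bigr)-2\ip b{\Psi_{X,X}(b)}\ge2(1-|q|-C\eps)\|b\|_2^2.
\]
So $\|b\|_2\le C\eta$ for large $d$. Also $\|a-1\|_1\le C\eta$, and thus $\|aa^*-1\|_2\le C\eta$.

Write $a=|a^*|w$ with $w$ unitary. Then $\|a-w\|_2\le\|aa^*-1\|_2\le C\eta$. Therefore $|X-wYw^*|_2=|Xw-wY|_2\le C\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{noniso}]
Suppose that $M\cong L(\mathbb F_n)$ and that $d$ is large. Lemmas~\ref{double} and~\ref{upgrade} give $K\ge1$, depending only on $q$, such that
\[
\gamma_2(2t)\le K(\gamma_2(t)^2+\eps),\qquad t\in\mathbb R.
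\]
Take $d$ so large that $\eps\le1/(4K^2)$. Then $\gamma_2(t)\le1/(2K)$ implies $\gamma_2(2t)\le1/(2K)$. By continuity of the deformation, $\gamma_2(2^{-k})\le1/(2K)$ for some $k$. Hence $\gamma_2(1)\le1/2$.

On the other hand, $L^2(\widetilde M)$ is a multiple of the coarse $M$-$\alpha_1(M)$ bimodule. So Lemma~\ref{larged}(i) gives, for every unitary $u$,
\[
|X-u\alpha_1(X)u^*|_2^2=2-2\ip u{\Psi_{X,\alpha_1(X)}(u)}\ge2-C\eps.
\]
This is a contradiction for large $d$.

Finally, $A_0(\mathbb R^d)$ has a unique trace. An isomorphism $A_q(\mathbb R^d)\cong A_0(\mathbb R^d)$ would therefore extend to an isomorphism $M\cong L(\mathbb F_d)$.
\end{proof}

\end{document}
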